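\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bj}{{\bf j}}
\newcommand{\bl}{{\bf l}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{Sharp bounds for strong maximal averages over spheres and other diagonal hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong spherical maximal operator takes the supremum of the averages of a function over all axis-parallel ellipsoids centered at a point of $\R^d$. We show that for $d \geq 4$ it is bounded on $L^p$ exactly when $p > \frac{d+1}{d-1}$. This is the conjectured range, and it improves the range $p > 2$ of Hickman and Zahl. We also prove the restricted weak type estimate at $p = \frac{d+1}{d-1}$. For the hypersurfaces $\sum_k |y_k|^{m_k} = 1$ we give a necessary and sufficient condition for boundedness when $p \leq 2$, and for all $p$ when $d \geq 4$ and the $m_k$ are equal. Similarly to [G], we interpolate a smoothing estimate of optimal order with a bound that uses only the size of the kernel, and we prove sharpness by testing on boxes.
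\end{abstract}

\section{Introduction and theorem statements}

We consider averages over a hypersurface in $\R^d$, $d \geq 2$, which is dilated independently in each coordinate. Let $m_1,...,m_d \geq 2$ be integers, and let $\sigma$ be the normalized surface measure on
$$\Sigma = \{y \in \R^d: |y_1|^{m_1} + ... + |y_d|^{m_d} = 1\} \eqno (1.1)$$
Write $ty = (t_1y_1,...,t_dy_d)$. Our operator is
$$Mf(x) = \sup_{t \in (0,\infty)^d} \int_{\Sigma} |f(x - ty)|\,d\sigma(y) \eqno (1.2)$$
We denote by $M_{loc}$ the operator in which the supremum is taken only over $t \in [1,2]^d$. Estimates are understood a priori, for continuous $f$ of compact support.

When every $m_k = 2$, $M$ is called the strong spherical maximal operator. Lee, Lee, and Oh [LLO2] showed that it can be bounded on $L^p$ only if $p > \frac{d+1}{d-1}$, and this condition has been conjectured to be sufficient; see [HZ]. The conjecture is known for $d = 2$ and $d = 3$. For $d \geq 4$ the best result we know of is boundedness for $p > 2$, due to Hickman and Zahl [HZ]. Our main theorem settles the remaining dimensions, together with the endpoint.

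\begin{theorem} Suppose $d \geq 4$ and $\Sigma$ is the unit sphere. Let $p_0 = \frac{d+1}{d-1}$.

\noindent {\bf 1)} $M$ is bounded on $L^p(\R^d)$ if and only if $p > p_0$.

\noindent {\bf 2)} $M$ is bounded from $L^{p_0,1}(\R^d)$ to $L^{p_0,\infty}(\R^d)$. The Lorentz space $L^{p_0,1}$ cannot be replaced by $L^{p_0,r}$ for any $r > 1$.
\end{theorem}

Theorem 1.1 will follow from results for the general surface $(1.1)$, which are expressed through the following index.

\begin{definition} For $\gamma > 0$, let
$$g(\gamma) = \min_{1 \leq i \leq d}\,\, \sum_{k \neq i} \min\Big(\frac{1}{m_k}, \gamma\Big) \eqno (1.3)$$
\end{definition}

\begin{theorem} Suppose $1 < p < \infty$, and let $p'$ be the conjugate exponent. If
$$g\Big(\frac{1}{2\max(p,p')}\Big) > \frac{1}{p}$$
then $M$ is bounded on $L^p(\R^d)$.
\end{theorem}

The index can be understood as follows. Near the $i$th coordinate axis, $\Sigma$ is the graph of a function which differs from a constant by an amount comparable to $\sum_{k \neq i}|y_k|^{m_k}$. The reciprocal of the Newton distance of this sum is $\sum_{k \neq i} \frac{1}{m_k}$, so the numbers $\frac{1}{m_k}$ in $(1.3)$ measure flatness. The truncation at $\gamma$ reflects the extra dilation parameters, which allow surfaces with many different centers to be tangent at a single point. If the $m_k$ are not too large then only the second effect matters, and we have an endpoint theorem.

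\begin{theorem} Suppose $d \geq 4$ and $m_k \leq d$ for all $k$. Let $p_0 = \frac{d+1}{d-1}$. Then $M$ is bounded from $L^{p_0,1}(\R^d)$ to $L^{p_0,\infty}(\R^d)$.
\end{theorem}

The plan of the proofs resembles that of Greenblatt's paper [G] on Radon transforms. There a Sobolev estimate of optimal order is interpolated with an estimate near $L^1$ that uses only the boundedness of a smoothed kernel. Nothing is lost in the interpolation, because one family of boxes is extremal at both ends.

The same thing happens here. Take $\Sigma$ to be the sphere and consider the part of $M_{loc}$ at frequency $\lambda$. Its kernel is bounded by $C\lambda$, so its $L^1$ norm is at most $C\lambda$. We will show that its $L^2$ norm is at most $C\lambda^{-(d-3)/4}$. Both bounds are attained on a box of dimensions $\lambda^{-1/2} \times ... \times \lambda^{-1/2} \times \lambda^{-1}$, and the interpolated power of $\lambda$ vanishes precisely at $p = \frac{d+1}{d-1}$. If the kernel bound is instead used as an $L^1$ to $L^{\infty}$ estimate, as in [G], one gets an $L^p$ improving theorem.

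\begin{theorem} Suppose $d \geq 4$ and $\Sigma$ is the unit sphere. Let $p_0 = \frac{d+1}{d-1}$. Then $M_{loc}$ is bounded from $L^{p_0,1}(\R^d)$ to $L^{d+1,\infty}(\R^d)$. It is also bounded from $L^p(\R^d)$ to $L^q(\R^d)$ whenever $p > p_0$ and $p \leq q \leq (d-1)p$.
\end{theorem}

Our last theorem gives the necessary conditions. It shows in particular that for $1 < p \leq 2$ the condition of Theorem 1.2 is both necessary and sufficient, for every $d$ and every choice of the $m_k$.

\begin{theorem}
\

\noindent {\bf 1)} Suppose $1 < p < \infty$ and $g(\frac{1}{2p'}) \leq \frac{1}{p}$. Then $M$ is not bounded from $L^{p,r}(\R^d)$ to $L^{p,\infty}(\R^d)$ for any $r > 1$.

\noindent {\bf 2)} Suppose $\Sigma$ is the unit sphere. If $1 \leq p \leq \frac{d+1}{d-1}$, or if $q > dp$, then $M_{loc}$ is not bounded from $L^p(\R^d)$ to $L^q(\R^d)$.
\end{theorem}

\noindent {\bf Extensions.}

The estimates extend to Borel functions by using lower semicontinuous majorants and monotone convergence. Theorem 1.1 then gives a differentiation theorem in the usual way. Namely, if $d \geq 4$ and $f$ is locally in $L^{p_0,1}$, then for almost every $x$ the averages $\int f(x - ty)\,d\sigma(y)$ tend to $f(x)$ as $\max_k t_k \rightarrow 0$, with no restriction on the eccentricity.

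Two questions are not settled here. Theorems 1.4 and 1.5 leave open the range $(d-1)p < q \leq dp$ for $M_{loc}$. Also, when $p > 2$ there can be a gap between Theorems 1.2 and 1.5, if $d \leq 3$ or if the $m_k$ are very unequal.

\section{Some background}

For isotropic dilations of the sphere, boundedness for $p > \frac{d}{d-1}$ is due to Stein [St1] when $d \geq 3$ and to Bourgain [B2] when $d = 2$. For $d \geq 3$, Bourgain [B1] proved the restricted weak type estimate at the endpoint. Part 2 of Theorem 1.1 is the $d$-parameter analogue of that result.

Maximal averages with several dilation parameters were studied by Marletta and Ricci [MR] and, for ellipses, by Erdo\u{g}an [E], among others. Lee, Lee, and Oh used local smoothing estimates to prove that the strong spherical maximal operator is bounded for $p > 4$ when $d = 2$ [LLO1], and for $p > \frac{2(d+1)}{d-1}$ when $d \geq 3$ [LLO2]. The sharp range $p > 3$ in the plane was reached by Chen, Guo, and Yang [CGY]; see also Zahl [Z]. The range $p > 2$ for $d \geq 3$ in [HZ] comes from estimating the volume of the intersection of two thin ellipsoidal shells. It is sharp when $d = 3$. To go below $p = 2$ we need an $L^2$ estimate with power decay in the frequency, and so we have to keep the oscillation.

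Several ingredients of our argument are borrowed. The $TT^*$ method for a linearized oscillatory maximal operator is the one used for the Schr\"odinger maximal function in one dimension [C] [KR]. Sj\"olin and Soria [SS] treated multiparameter operators of that kind, and Stein and Wainger [SW] used the method with a supremum over scales. In effect we apply $TT^*$ only to pairs of centers with the same last coordinate. Restricting the centers to slices is also an idea of [HZ], where the slices are lines. The summation over frequencies at the endpoint is Bourgain's argument from [B1]. For the sphere, the boxes in Section 7 are essentially the example of [LLO2].

\section{Examples}

\noindent {\bf Example 1.}

Let $\Sigma$ be the sphere, with $d \geq 4$. Then $g(\gamma) = (d-1)\gamma$ for $\gamma \leq \frac{1}{2}$. The inequality $g(\frac{1}{2p'}) > \frac{1}{p}$ says that $p - 1 > \frac{2}{d-1}$, that is, $p > \frac{d+1}{d-1}$. The inequality $g(\frac{1}{2p}) > \frac{1}{p}$ always holds, since $d - 1 > 2$. Thus Theorems 1.2, 1.3, and 1.5 together prove Theorem 1.1. For $d = 2$ and $d = 3$ our $L^2$ estimate has no decay, and we do not recover the results of [CGY] and [HZ].

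\medskip
\noindent {\bf Example 2.}

Suppose $d \geq 4$ and every $m_k = m$. Then $g(\gamma) = (d-1)\min(\frac{1}{m},\gamma)$. By Theorems 1.2 and 1.5, $M$ is bounded on $L^p$ if and only if
$$p > \max\Big(\frac{d+1}{d-1}, \frac{m}{d-1}\Big)$$
The second number is the Newton distance at the flattest points of $\Sigma$.

\medskip
\noindent {\bf Example 3.}

Suppose $d \geq 4$, $m_1 = m$, and all other $m_k = 2$. Then $g(\gamma) = (d-2)\gamma + \min(\frac{1}{m},\gamma)$ for $\gamma \leq \frac{1}{2}$. Again $g(\frac{1}{2p}) > \frac{1}{p}$ for all $p$, and $M$ is bounded on $L^p$ if and only if
$$p > \max\Big(\frac{d+1}{d-1}, \frac{dm}{(d-2)m + 2}\Big)$$
When $m > d+1$, the critical exponent comes from flatness in one variable combined with tangency in the others.

\section{The proof of Theorem 1.2}

Throughout the proofs, constants may depend on $d$, the $m_k$, and the exponents. We write $n = d - 1$. We let $N_k$ be the Hardy--Littlewood maximal operator in the $k$th variable, and $N = N_1 \cdots N_d$. We may assume $f \geq 0$.

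\medskip
\noindent {\bf A decomposition of the operator.}

At each point of $\Sigma$ one has $|y_i|^{m_i} \geq \frac{1}{d}$ for some $i$. After reflecting and permuting coordinates, it is enough in Theorems 1.2--1.4 to treat the part of $\Sigma$ where all $y_k > 0$ and $y_d^{m_d} \geq \frac{1}{d}$. We keep the notation $M$ and $M_{loc}$ for the corresponding operators.

We divide this part into the pieces where $2^{-l_k - 1} < y_k \leq 2^{-l_k}$ for all $k$. Here $\bl = (l_1,...,l_d)$ has nonnegative integer entries and $2^{m_dl_d} \leq d$. We put $|\bl| = \sum_k l_k$. On such a piece write $t_k = 2^{j_k + l_k}\theta_k$, with $j_k \in \Z$ and $\theta_k \in [1,2]$, and substitute $u_k = 2^{l_k}\theta_k y_k \in [\frac{1}{2},2]$. Then $ty = 2^{\bj}u = (2^{j_1}u_1,...,2^{j_d}u_d)$. The equation of $\Sigma$ becomes $P_a(u) = 1$, where
$$P_a(u) = \sum_{k=1}^d a_ku_k^{m_k}, \qquad 2^{-m_k(l_k + 1)} \leq a_k \leq 2^{-m_kl_k} \eqno (4.1)$$
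Fix a smooth $\chi \geq 0$ supported in $(\frac{1}{4},4)$ and equal to $1$ on $[\frac{1}{2},2]$. Since $d\sigma \leq C\delta(\sum_k y_k^{m_k} - 1)\,dy$, the integral over our piece is at most
$$C2^{-|\bl|}\int f(x - 2^{\bj}u)\,\delta(P_a(u) - 1)\prod_{k=1}^d\chi(u_k)\,du$$

Next we decompose the delta function. Let $\eta$ be smooth, supported in $(-2,2)$, and equal to $1$ on $[-1,1]$. Let $\beta_1 = \eta$, and for $\lambda = 2,4,8,...$ let $\beta_{\lambda}(s) = \eta(s/\lambda) - \eta(2s/\lambda)$. Put $\psi_{\lambda}(z) = \frac{1}{2\pi}\int \beta_{\lambda}(s)e^{isz}\,ds$, and define
$$K_{\lambda,a}(u) = \psi_{\lambda}(P_a(u) - 1)\prod_{k=1}^d\chi(u_k), \qquad A_{\lambda,a,\bj}f(x) = \int f(x - 2^{\bj}u)K_{\lambda,a}(u)\,du \eqno (4.2)$$
Let $M_{\lambda,\bl}f$ be the supremum of $|A_{\lambda,a,\bj}f|$ over all $\bj \in \Z^d$ and all $a$ as in $(4.1)$. The partial sums of $\sum_{\lambda}\psi_{\lambda}$ form an approximate identity. Since $f$ is continuous and $\nabla P_a \neq 0$ on the support of the cutoff, it follows that
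$$Mf \leq C\sum_{\bl}\sum_{\lambda} 2^{-|\bl|}M_{\lambda,\bl}f \eqno (4.3)$$

We will use the notation
$$\lambda_k = 2^{-m_kl_k}\lambda, \qquad \Lambda = \prod_{k=1}^{n}(1 + \lambda_k)^{-1/2}, \qquad \kappa = \frac{\Lambda}{\lambda}$$
Note that $\frac{\lambda}{d} \leq \lambda_d \leq \lambda$ and $\kappa \geq c\lambda^{-(d+1)/2}$. We have $|\psi_{\lambda}| \leq C\lambda$ and $\int|\psi_{\lambda}| \leq C$, while $\partial_kP_a \geq c\lambda_k/\lambda$ on $(\frac{1}{4},4)^d$. Hence for each $k$,
$$|K_{\lambda,a}(u)| \leq C\lambda, \qquad \int|K_{\lambda,a}(u)|\,du_k \leq C\frac{\lambda}{\lambda_k} \eqno (4.4)$$
The first inequality, and the second with $k = d$, give the two elementary estimates
$$M_{\lambda,\bl}f \leq C\lambda Nf, \qquad \|M_{\lambda,\bl}f\|_{\infty} \leq C\|f\|_{\infty} \eqno (4.5)$$

\medskip
\noindent {\bf The $L^2$ estimate.}

Let $b^k_{\tau}(u) = e^{i\tau u^{m_k}}\chi(u)$ and $b^k_{j,\tau}(u) = 2^{-j}b^k_{\tau}(2^{-j}u)$. Let $T^k_{j,\tau}$ be convolution with $b^k_{j,\tau}$ in the $k$th variable. Because $P_a$ is a sum of functions of one variable, we have
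$$A_{\lambda,a,\bj}f = \frac{1}{2\pi}\int\beta_{\lambda}(s)e^{-is}\,T^1_{j_1,sa_1}\cdots T^d_{j_d,sa_d}f\,ds \eqno (4.6)$$
If $\lambda \geq 2$, then on the support of $\beta_{\lambda}$ the number $sa_k$ lies in
$$E_k = \{\tau: 2^{-m_k-1}\lambda_k \leq |\tau| \leq 2\lambda_k\}$$
Suppose $\lambda_k \geq 1$ and $\tau \in E_k$. Van der Corput's lemma ([St3], Chapter VIII) gives $|\widehat{b^k_{\tau}}| \leq C\lambda_k^{-1/2}$. Integration by parts shows that there is a $C_0 > 1$ such that for every $L$ and for $\nu = 0,1,2$,
$$|\partial_{\xi}^{\nu}\widehat{b^k_{\tau}}(\xi)| \leq C_L(\lambda_k + |\xi|)^{-L} \qquad {\rm unless}\quad C_0^{-1}\lambda_k \leq |\xi| \leq C_0\lambda_k \eqno (4.7)$$

Let $\Phi(v) = |v|^{-1/2}$ for $|v| \leq 4$ and $\Phi(v) = 0$ otherwise, and let $\Phi_j(v) = 2^{-j}\Phi(2^{-j}v)$.

\begin{lemma} For all $j,j' \in \Z$, $\tau,\tau' \in E_k$, and $x,x' \in \R$ one has
$$\Big|\int b^k_{j,\tau}(x - y)\overline{b^k_{j',\tau'}(x' - y)}\,dy\Big| \leq C(1 + \lambda_k)^{-1/2}\big(\Phi_j(x - x') + \Phi_{j'}(x - x')\big)$$
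\end{lemma}

\begin{proof} By symmetry assume $j \leq j'$. Put $m = m_k$, $\rho = 2^{j - j'}$, and $w = 2^{-j'}(x - x')$. The integral equals
$$2^{-j'}\int e^{i\varphi(u)}\chi(u)\chi(\rho u - w)\,du, \qquad \varphi(u) = \tau u^m - \tau'(\rho u - w)^m \eqno (4.8)$$
It vanishes unless $|w| \leq 4$. We claim that on the interval where $u$ and $\rho u - w$ both lie in $(\frac{1}{4},4)$,
$$|\varphi'(u)| + |\varphi''(u)| \geq 2c\lambda_k|w|$$
for some $c > 0$. If $\rho$ is below a small constant, the first term of $\varphi$ dominates and $|\varphi'|$ is comparable to $\lambda_k$. Otherwise the claim follows from the identity
$$u\varphi''(u) - (m-1)\varphi'(u) = -m(m-1)\tau'\rho w(\rho u - w)^{m-2}$$
Since $\varphi$ is a polynomial of degree at most $m$, we can divide the interval into boundedly many subintervals, on each of which either $|\varphi''| \geq c\lambda_k|w|$, or else $\varphi'$ is monotone and $|\varphi'| \geq c\lambda_k|w|$. Van der Corput's lemma now bounds $(4.8)$ by $C2^{-j'}\min(1,(\lambda_k|w|)^{-1/2})$. For $|w| \leq 4$ this is at most $C2^{-j'}(1 + \lambda_k)^{-1/2}|w|^{-1/2}$.
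\end{proof}

For a function $f$ on $\R^n$, let ${\cal T}f$ be the supremum of $|T^1_{j_1,\tau_1}\cdots T^n_{j_n,\tau_n}f|$ over all $j_k \in \Z$ and $\tau_k \in E_k$. Let ${\cal T}_0f$ be the same supremum with every $j_k = 0$.

\begin{lemma} One has $\|{\cal T}f\|_{L^2(\R^n)} + \|{\cal T}_0f\|_{L^4(\R^n)} \leq C\Lambda^{1/2}\|f\|_{L^2(\R^n)}$.
\end{lemma}

\begin{proof} It suffices to bound uniformly the linear operators $U$ obtained by letting $j_k$ and $\tau_k$ be measurable functions of $x$ with finitely many values. The kernel of $UU^*$ is a product of $n$ integrals of the kind in Lemma 4.1. Multiplying out the resulting bounds, we see that $\|U^*h\|_2^2$ is at most $C\Lambda$ times the sum over all $I \subset \{1,...,n\}$ of
$$\int\!\!\int |h(x)||h(x')|\prod_{k \in I}\Phi_{j_k(x)}(x_k - x_k')\prod_{k \notin I}\Phi_{j_k(x')}(x_k - x_k')\,dx\,dx' \eqno (4.9)$$
Write $x = (x_I,x_{I^c})$ and define
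$$V_If(x) = \int f(y_I,x_{I^c})\prod_{k \in I}\Phi_{j_k(x)}(x_k - y_k)\,dy_I$$
with $V_{\emptyset}$ the identity. The function $\Phi$ is even, integrable, and decreasing in $|v|$. So $V_I$ is dominated by a constant times the composition of the $N_k$ for $k \in I$, and is bounded on $L^2$.

In $(4.9)$, fix $z = (x_I',x_{I^c})$ and integrate first in $x_I$ and $x'_{I^c}$. The point $x$ depends only on $x_I$ and $z$, and the point $x'$ depends only on $x'_{I^c}$ and $z$. Hence these two integrals separate, and $(4.9)$ equals
$$\int (V_I^*|h|)(z)\,(V_{I^c}^*|h|)(z)\,dz \leq C\|h\|_2^2$$
This proves the bound for ${\cal T}$.

If every $j_k = 0$, the kernel of $UU^*$ is at most $C\Lambda\prod_k|x_k - x_k'|^{-1/2}$. Fractional integration in one variable at a time, together with Minkowski's inequality, shows that $UU^*$ maps $L^{4/3}$ to $L^4$ with norm at most $C\Lambda$. This proves the bound for ${\cal T}_0$.
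\end{proof}

The last variable is treated differently. The parameter $a_d$ can be absorbed into the variable of integration in $(4.6)$, so that no supremum over it has to be taken.

\begin{lemma} One has $\|M_{\lambda,\bl}f\|_2 \leq C(\lambda\Lambda)^{1/2}\|f\|_2 = C\lambda\kappa^{1/2}\|f\|_2$.
\end{lemma}

\begin{proof} For $\lambda \leq d$ this follows from $(4.5)$, so assume $\lambda > d$. For $\tau \in E_d$ write $b^d_{\tau} = \tilde{b}_{\tau} + c_{\tau}\chi$, where $\int\tilde{b}_{\tau} = 0$. By $(4.7)$ we have $|c_{\tau}| \leq C\lambda^{-d}$. The contribution of $c_{\tau}\chi$ to $(4.6)$ is therefore at most $C\lambda^{1-d}Nf$, which satisfies the required estimate.

Let $\tilde{T}_{j,\tau}$ be defined like $T^d_{j,\tau}$, with $\tilde{b}_{\tau}$ in place of $b^d_{\tau}$. The Fourier transform of $\tilde{b}_{\tau}$ is $O(\lambda^{-1/2})$ when $C_0^{-1}\lambda_d \leq |\xi| \leq C_0\lambda_d$. By $(4.7)$ it is $O(\lambda^{-1}\min(|\xi|,|\xi|^{-1}))$ for all other $\xi$. Since $|E_d| \leq 4\lambda$, Plancherel's theorem gives
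$$\sum_{j \in \Z}\int_{E_d}\|\tilde{T}_{j,\tau}f\|_2^2\,d\tau \leq C\|f\|_2^2 \eqno (4.10)$$
In the remaining part of $(4.6)$ we take absolute values inside the integral and substitute $\tau = sa_d$, recalling that $a_d \geq c$. With ${\cal T}$ acting in the first $n$ variables, this part is at most
$$C\int_{E_d}{\cal T}(\tilde{T}_{j_d,\tau}f)(x)\,d\tau \leq C\lambda^{1/2}\Big(\sum_{j \in \Z}\int_{E_d}\big({\cal T}(\tilde{T}_{j,\tau}f)(x)\big)^2\,d\tau\Big)^{1/2} \eqno (4.11)$$
The right side does not depend on $a$ or $\bj$. We take its $L^2$ norm, apply Lemma 4.2 for each fixed $j$, $\tau$, and $x_d$, and then use $(4.10)$.
\end{proof}

\noindent {\bf Interpolation.}

If $1 < p \leq 2$, we interpolate Lemma 4.3 with the bound $C\lambda$ that $(4.5)$ gives on $L^{p_1}$, where $p_1 > 1$ is close to $1$. Since $\kappa \geq c\lambda^{-(d+1)/2}$, for each $\epsilon > 0$ we obtain
$$\|M_{\lambda,\bl}f\|_p \leq C_{\epsilon}\lambda^{1+\epsilon}\kappa^{1/p'}\|f\|_p = C_{\epsilon}\lambda^{1/p + \epsilon}\Lambda^{1/p'}\|f\|_p \eqno (4.12)$$
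If $p > 2$, we interpolate with the $L^{\infty}$ bound in $(4.5)$ instead, and get the constant $C(\lambda\Lambda)^{1/p}$. Thus with $\gamma = \frac{1}{2\max(p,p')}$, in both cases the $L^p$ norm of $M_{\lambda,\bl}$ is at most $C_{\epsilon}\lambda^{1/p+\epsilon}\prod_{k=1}^n(1 + \lambda_k)^{-\gamma}$.

If $0 < \gamma_k < \min(\frac{1}{m_k},\gamma)$, then
$$\sum_{l_k \geq 0}2^{-l_k}(1 + \lambda_k)^{-\gamma} \leq \lambda^{-\gamma_k}\sum_{l_k \geq 0}2^{-l_k(1 - m_k\gamma_k)} \leq C\lambda^{-\gamma_k}$$
The index $l_d$ takes boundedly many values. Because $g(\gamma) > \frac{1}{p}$, we can choose the $\gamma_k$ and $\epsilon$ so that $\sum_{k=1}^n\gamma_k > \frac{1}{p} + \epsilon$. The series $(4.3)$ then has $L^p$ norm at most $C\|f\|_p$, and Theorem 1.2 is proved. \qed

\section{The proof of Theorem 1.3}

\noindent {\bf Motivation.}

At the endpoint we cannot afford the factor $\lambda^{\epsilon}$ in $(4.12)$. It arose because the strong maximal function is not of weak type $(1,1)$. We remove it by estimating the adjoint of the linearized operator in a high $L^s$ norm. The adjoint is a sum over the scales $\bj$. If $j_k < j_k'$, then in the $k$th variable the term at scale $\bj$ is an average of thin shells, while the term at scale $\bj'$ is essentially constant over distances much longer than their thickness. So distinct scales interact weakly.

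\medskip
\noindent {\bf The main argument.}

Let $F$ and $X$ be sets of finite positive measure, and suppose $0 \leq f \leq 1_F$.

\begin{lemma} Suppose $\lambda \geq 2$ and $\lambda_k \geq \lambda^{1/2}$ for $k = 1,...,d$. Then for both $s = 2$ and $s = 2d$,
$$\int_X M_{\lambda,\bl}f \leq C\lambda|F|\Big(\frac{\kappa|X|}{|F|}\Big)^{1/s} \eqno (5.1)$$
\end{lemma}

\begin{proof} The case $s = 2$ follows from Lemma 4.3. For $s = 2d$, let $\bj(x)$ and $a(x)$ be measurable choices of the parameters with finitely many values, and let $|h| \leq 1_X$. Let $h_{\bj}$ be the restriction of $h$ to the set where $\bj(x) = \bj$. Write $D_{\bj}K(y) = 2^{-j_1 - ... - j_d}K(2^{-\bj}y)$ and define
$$G_{\bj}(y) = \lambda^{-1}\int h_{\bj}(x)\,D_{\bj}K_{\lambda,a(x)}(x - y)\,dx$$
Then $\int h(x)A_{\lambda,a(x),\bj(x)}f(x)\,dx = \lambda\int f\sum_{\bj}G_{\bj}$. By H\"older's inequality, it suffices to prove
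$$\int\Big|\sum_{\bj}G_{\bj}\Big|^{2d} \leq C\kappa|X| \eqno (5.2)$$

{\it Step 1: Majorants.} Let $\omega_{\rho}(v) = \frac{1}{\pi}\frac{\rho}{\rho^2 + v^2}$, so that $\omega_{\rho} * \omega_{\rho'} = \omega_{\rho + \rho'}$. Let $w(u) = \prod_k\omega_1(u_k)$, and put
$$W_{\bj} = |h_{\bj}| * D_{\bj}w, \qquad W = \sum_{\bj}W_{\bj}, \qquad Y = W + \sum_{k=1}^dN_kW$$
By $(4.4)$ we have $|G_{\bj}| \leq CW_{\bj} \leq C$. The $h_{\bj}$ have disjoint supports, so $\int W\zeta \leq C\int_XN\zeta$ for every $\zeta \geq 0$. By duality $\int W^s \leq C_s|X|$, and hence $\int Y^s \leq C_s|X|$, for every $1 < s < \infty$.

Let $\Omega = \{Y > \lambda^{1/(4d)}\}$. Then $\int_{\Omega}Y^s \leq \lambda^{-L/(4d)}\int Y^{s+L}$. Taking $L$ large and recalling that $\kappa \geq c\lambda^{-(d+1)/2}$, we get
$$\int_{\Omega}Y^s \leq C_s\kappa|X| \qquad (1 \leq s < \infty) \eqno (5.3)$$

{\it Step 2: Frequency localization.} Let $\phi$ be an even smooth function, compactly supported in $\R - \{0\}$ and equal to $1$ on $[C_0^{-1},C_0]$. Define $H_{\bj}$ by
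$$\widehat{H_{\bj}}(\xi) = \widehat{G_{\bj}}(\xi)\prod_{k=1}^d\phi(2^{j_k}\xi_k/\lambda_k)$$
By $(4.7)$ and the hypothesis $\lambda_k \geq \lambda^{1/2}$, applying the multiplier $\phi(\xi/\lambda_k)$ to $b^k_{\tau}$ changes it by at most $C_L\lambda^{-L}\omega_1$, for any $L$. Since $K_{\lambda,a}(u) = \frac{1}{2\pi}\int\beta_{\lambda}(s)e^{-is}\prod_kb^k_{sa_k}(u_k)\,ds$, it follows that
$$|G_{\bj} - H_{\bj}| \leq C\lambda^{-d}W_{\bj} \eqno (5.4)$$
In particular $|H_{\bj}| \leq CW_{\bj} \leq C$, and the sum of the errors $G_{\bj} - H_{\bj}$ satisfies $(5.2)$.

Let $S = (\sum_{\bj}|H_{\bj}|^2)^{1/2}$, so that $S \leq CY$. On the support of $\widehat{H_{\bj}}$, each $|\xi_k|$ is comparable to $2^{-j_k}\lambda_k$. The Littlewood--Paley inequality for dyadic rectangles ([St2], Chapter IV) therefore gives $\|\sum_{\bj}H_{\bj}\|_{2d} \leq C\|S\|_{2d}$. It remains to show that $\int S^{2d} \leq C\kappa|X|$. Lemma 4.3 and duality give $\|G_{\bj}\|_2^2 \leq C\kappa\|h_{\bj}\|_2^2$, so
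$$\int S^2 \leq C\kappa|X| \eqno (5.5)$$

{\it Step 3: The interaction of two scales.} Let $*_k$ denote convolution in the $k$th variable. For $r > 0$ and $0 < v' < 4$ one has $\omega_r(v - v') \leq C\max(1,r^{-1})\omega_{1+r}(v)$. So the second inequality in $(4.4)$ gives
$$\lambda^{-1}|K_{\lambda,a}| *_k \omega_r \leq C\lambda_k^{-1}\max(1,r^{-1})\,w *_k \omega_r$$
Suppose $j_k' - j_k = \Delta > 0$, and put $\rho = 2^{j_k'}/\lambda_k$. We use the last inequality with $r = 2^{\Delta}/\lambda_k$, apply $D_{\bj}$, and integrate against $|h_{\bj}|$. Together with $(5.4)$ this yields
$$|H_{\bj}| *_k \omega_{\rho} \leq C\max(2^{-\Delta},\lambda^{-1/2})\,W_{\bj} *_k \omega_{\rho}$$
On the other hand, $\widehat{H_{\bj'}}$ is supported where $|\xi_k| \leq C/\rho$. Thus $H_{\bj'}$ is reproduced by convolution in the $k$th variable with a Schwartz function at scale $\rho$. The Cauchy--Schwarz inequality then gives $|H_{\bj'}|^2 \leq C|H_{\bj'}|^2 *_k \omega_{\rho}$. We conclude that
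$$\int|H_{\bj}||H_{\bj'}|^2 \leq C\max(2^{-\Delta},\lambda^{-1/2})\int(W_{\bj} *_k \omega_{\rho})|H_{\bj'}|^2 \eqno (5.6)$$

{\it Step 4: Summation.} We expand $S^{2d}$ as the sum of $|H_{\bj^1}|^2\cdots|H_{\bj^d}|^2$ over all $d$-tuples $(\bj^1,...,\bj^d)$. We classify a tuple by its diameter $\Delta$ in the $\ell^{\infty}$ norm of $\Z^d$. Since $|H_{\bj}| \leq C$, the tuples with $\Delta = 0$ contribute at most $C\int S^2$. A tuple with $\Delta > 0$ contains two members $\bj$ and $\bj'$ with $j_k' - j_k = \Delta$ for some $k$.

Suppose first that $1 < 2^{\Delta} \leq \lambda^{1/2}$. Since $W_{\bj} \leq 1$, $(5.6)$ shows that the integral of the product is at most $C2^{-\Delta}\|H_{\bj'}\|_2^2$. At most $C\Delta^{d^2}$ tuples of diameter $\Delta$ contain a given $\bj'$. So all these tuples together contribute at most $C\sum_{\Delta}\Delta^{d^2}2^{-\Delta}\int S^2$, which is at most $C\kappa|X|$ by $(5.5)$.

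The sum over the tuples with $2^{\Delta} > \lambda^{1/2}$ is at most $CS^{2d-4}V$, where
$$V = \sum_{k=1}^d\,\sum_{\bj'}\,\sum_{\bj:\,2^{j_k' - j_k} > \lambda^{1/2}}|H_{\bj}||H_{\bj'}|^2 \leq CY^3$$
In $(5.6)$ the number $\rho$ does not depend on $\bj$, and $\sum_{\bj}W_{\bj} *_k \omega_{\rho} \leq CN_kW$. Hence by $(5.5)$ and $(5.3)$,
$$\int V \leq C\lambda^{-1/2}\int YS^2 \leq C\lambda^{-1/2}\Big(\lambda^{1/(4d)}\int S^2 + \int_{\Omega}Y^3\Big) \leq C\lambda^{-1/2 + 1/(4d)}\kappa|X|$$
Splitting along $\Omega$ once more, we obtain
$$\int S^{2d-4}V \leq C\lambda^{(2d-4)/(4d)}\int V + C\int_{\Omega}Y^{2d-1} \leq C\kappa|X|$$
This proves $(5.2)$, and with it the lemma.
\end{proof}

We now sum $(4.3)$. Fix $\bl$. Since every $m_k \leq d$, we have
$$\kappa \leq \lambda^{-(d+1)/2}\,2^{d|\bl|/2}$$
Let $Z = 2^{d|\bl|/2}|X|/|F|$. For the $\lambda$ covered by Lemma 5.1, the right side of $(5.1)$ is at most $C|F|\lambda^{1 - (d+1)/(2s)}Z^{1/s}$. The power of $\lambda$ is positive for $s = 2d$. It is negative for $s = 2$, because $d \geq 4$. We use $s = 2d$ when $\lambda \leq Z^{2/(d+1)}$ and $s = 2$ otherwise. As $p_0' = \frac{d+1}{2}$, the sum over these $\lambda$ is at most
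$$C|F|Z^{2/(d+1)} = C2^{d|\bl|/(d+1)}|F|^{1/p_0}|X|^{1/p_0'}$$

Every other $\lambda$ satisfies $\lambda \leq 2^{2d|\bl|}$. By $(4.12)$, the $L^{p_0}$ norm of $M_{\lambda,\bl}$ is at most $C_{\epsilon}\lambda^{\epsilon}2^{d|\bl|/(d+1)}$. So the sum over these $\lambda$ obeys the same bound, with an extra factor $2^{2d\epsilon|\bl|}$. We choose $\epsilon$ with $2d\epsilon < \frac{1}{d+1}$, multiply by $2^{-|\bl|}$, and sum in $\bl$. The result is
$$\int_XMf \leq C|F|^{1/p_0}|X|^{1/p_0'} \eqno (5.7)$$

A general continuous $f \geq 0$ is the sum over $\nu \in \Z$ of the continuous functions $\min(f,2^{\nu+1}) - \min(f,2^{\nu})$, which are bounded by $2^{\nu}1_{\{f > 2^{\nu}\}}$. Applying $(5.7)$ to each of them gives $\int_XMf \leq C\|f\|_{L^{p_0,1}}|X|^{1/p_0'}$ for every $X$. This is Theorem 1.3. \qed

\section{The proof of Theorem 1.4}

When $t \in [1,2]^d$ we may take $\bj = -\bl$ in the decomposition of Section 4. So $(4.3)$ holds for $M_{loc}$, with $M_{\lambda,\bl}f$ replaced by $M'_{\lambda,\bl}f = \sup_a|A_{\lambda,a,-\bl}f|$. We first show that
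$$\Big\|\sup_a|A_{\lambda,a,0}f|\Big\|_{\infty} \leq C\lambda\|f\|_1, \qquad \Big\|\sup_a|A_{\lambda,a,0}f|\Big\|_4 \leq C(\lambda\Lambda)^{1/2}\|f\|_2 \eqno (6.1)$$
The first inequality follows from $(4.4)$, as does the second if $\lambda = 1$. For $\lambda \geq 2$ we argue as in $(4.11)$, with $T^d_{0,\tau}$ in place of $\tilde{T}_{j,\tau}$, and use the bound for ${\cal T}_0$ in Lemma 4.2. For fixed $x_d$, this bounds the $L^4(\R^n)$ norm of the supremum by $C(\lambda\Lambda)^{1/2}\zeta(x_d)$, where
$$\zeta(x_d)^2 = \int_{\R}\|T^d_{0,\tau}f(\cdot,x_d)\|_{L^2(\R^n)}^2\,d\tau \leq C\int_{1/4}^4\|f(\cdot,x_d - u)\|_{L^2(\R^n)}^2\,du$$
The last step is Plancherel's theorem in $\tau$, after the substitution $v = u^2$. Thus both the $L^2$ and $L^{\infty}$ norms of $\zeta$ are at most $C\|f\|_2$. So is its $L^4$ norm, and $(6.1)$ follows.

Passing from $\bj = 0$ to $\bj = -\bl$ multiplies an $L^p$ to $L^q$ norm by $2^{|\bl|(1/p - 1/q)}$. For the sphere, $(\lambda\Lambda)^{1/2} \leq \lambda^{-(d-3)/4}2^{|\bl|/2}$. Hence if $0 \leq f \leq 1_F$,
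$$\int_XM'_{\lambda,\bl}f \leq C\min\Big(\lambda 2^{|\bl|}|F||X|,\,\,\lambda^{-(d-3)/4}2^{3|\bl|/4}|F|^{1/2}|X|^{3/4}\Big)$$
The sum over $\lambda$ is at most a constant times the geometric mean of these two expressions with weights $\frac{d-3}{d+1}$ and $\frac{4}{d+1}$. This mean is $2^{d|\bl|/(d+1)}|F|^{1/p_0}|X|^{d/(d+1)}$. We multiply by $2^{-|\bl|}$, sum in $\bl$, and pass to general $f$ as in Section 5. This proves the $L^{p_0,1}$ to $L^{d+1,\infty}$ estimate.

Real interpolation with the $L^{\infty}$ bound gives boundedness from $L^p$ to $L^{(d-1)p}$ for $p > p_0$. Theorem 1.2 gives the case $q = p$, and H\"older's inequality gives the $q$ in between. \qed

\section{The proof of Theorem 1.5}

\noindent {\bf Motivation.}

We test $M$ on thin boxes. In the directions where $\Sigma$ is very flat, we take the box to be long and use the flat part of the surface. In the other directions the box is short. There we use the dilation parameters to make the surface tangent to the box at its center, which can be done for all $x$ in a fixed open set. The choice of $t$ will not depend on the thickness of the box. So the contributions of boxes of different thicknesses add up, and this handles the case of equality.

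\medskip
\noindent {\bf The main argument.}

We may assume that the minimum defining $g(\frac{1}{2p'})$ is attained at $i = d$. Let $I$ be the set of $k \leq n$ with $\frac{1}{m_k} < \frac{1}{2p'}$, let $J$ consist of the other $k \leq n$, and let $J^+ = J \cup \{d\}$. Put
$$\alpha = \sum_{k \in I}\frac{1}{m_k} + \frac{|J|}{2}, \qquad \beta = 1 + \frac{|J|}{2}$$
The hypothesis of part 1 says exactly that $\alpha \leq \beta/p$. For a large constant $C_1$ and small $\delta > 0$, let $B_{\delta}$ be the set of $z \in \R^d$ such that
$$|z_k| \leq C_1 \quad (k \in I), \qquad |z_k| \leq C_1\delta^{1/2} \quad (k \in J), \qquad \Big|\sum_{k \in J^+}z_k\Big| \leq C_1\delta$$
These sets are nested, and $|B_{\delta}|$ is a constant times $\delta^{\beta}$.

Let $Q$ be a small cube centered at $\frac{3}{2\sqrt{d}}(1,...,1)$. For $x \in Q$ let $\mu = \sum_{k \in J^+}x_k/m_k$. Define $y^0 \in \Sigma$ and $t = t(x)$ by
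$$y_k^0 = \Big(\frac{x_k}{m_k\mu}\Big)^{1/m_k},\quad t_k = \frac{x_k}{y_k^0} \quad (k \in J^+), \qquad\quad y_k^0 = 0,\quad t_k = 1 \quad (k \in I) \eqno (7.1)$$
For $k \in J^+$ these numbers are bounded above and below, and $m_k(y_k^0)^{m_k - 1} = t_k/\mu$.

Consider the $y \in \Sigma$ with $y_d > 0$ such that $|y_k| \leq \delta^{1/m_k}$ for $k \in I$ and $|y_k - y_k^0| \leq \delta^{1/2}$ for $k \in J$. They form a set of surface measure at least $c\delta^{\alpha}$, on which $|y_d - y_d^0| \leq C\delta^{1/2}$. Expanding $(1.1)$ about $y^0$ gives $\sum_{k \in J^+}t_k(y_k - y_k^0) = O(\delta)$ for these $y$. Since $x_k = t_ky_k^0$ for $k \in J^+$, we have $x - ty \in B_{\delta}$ if $C_1$ is large enough. Therefore
$$\int_{\Sigma}1_{B_{\delta}}(x - t(x)y)\,d\sigma(y) \geq c\delta^{\alpha} \geq c\delta^{\beta/p} \qquad (x \in Q) \eqno (7.2)$$

Let $f_{\nu}$ be a continuous function lying between the characteristic functions of $B_{2^{-\nu}}$ and $2B_{2^{-\nu}}$. Fix a large $\nu_0$, and for a positive integer $R$ let
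$$f = \sum_{\nu = \nu_0 + 1}^{\nu_0 + R}2^{\nu\beta/p}f_{\nu}$$
By $(7.2)$, $Mf \geq cR$ on $Q$. The decreasing rearrangement of $f$ is supported in a fixed bounded interval, and at $s > 0$ it is at most $C\min(s^{-1/p},2^{R\beta/p})$. Hence $\|f\|_{L^{p,r}} \leq CR^{1/r}$. Letting $R \rightarrow \infty$ proves part 1.

For the sphere we take $I = \emptyset$. Then $\alpha \leq \beta/p$ means $p \leq \frac{d+1}{d-1}$, and $(7.1)$ becomes $t_k = (x_k\sum_ix_i)^{1/2}$. This equals $\frac{3}{2}$ at the center of $Q$, so $t(x) \in [1,2]^d$ if $Q$ is small. Thus $M_{loc}f \geq cR$ on $Q$, while $\|f\|_p \leq CR^{1/p}$. This rules out every $q$ when $1 < p \leq \frac{d+1}{d-1}$. It also rules out $p = 1$, since the test functions are supported in a fixed bounded set.

Finally, let $f$ be a bump function adapted to the $\delta$-neighborhood of the unit sphere and equal to $1$ there. Then $\|f\|_p \leq C\delta^{1/p}$, and $M_{loc}f(x) \geq 1$ for $|x| < \delta$. An $L^p$ to $L^q$ bound therefore forces $\delta^{d/q} \leq C\delta^{1/p}$ for all small $\delta$, so $q \leq dp$. This proves part 2. \qed

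\section{References}

\setlength{\parindent}{0pt}\setlength{\parskip}{4pt}

[B1] J. Bourgain, {\it Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 301} (1985), 499-502.

[B2] J. Bourgain, {\it Averages in the plane over convex curves and maximal operators}, J. Analyse Math. {\bf 47} (1986), 69-85.

[C] L. Carleson, {\it Some analytic problems related to statistical mechanics}, in Euclidean Harmonic Analysis, Lecture Notes in Math. {\bf 779}, Springer, 1980, 5-45.

[CGY] M. Chen, S. Guo, T. Yang, {\it A multi-parameter cinematic curvature}, arXiv preprint, 2023.

[E] M. B. Erdo\u{g}an, {\it Mapping properties of the elliptic maximal function}, Rev. Mat. Iberoamericana {\bf 19} (2003), 221-234.

[G] M. Greenblatt, {\it Smoothing theorems for Radon transforms over hypersurfaces and related operators}, arXiv preprint, 2019.

[HZ] J. Hickman, J. Zahl, {\it Improved $L^p$ bounds for the strong spherical maximal operator}, Israel J. Math.; arXiv:2502.02795.

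[KR] C. E. Kenig, A. Ruiz, {\it A strong type $(2,2)$ estimate for a maximal operator associated to the Schr\"odinger equation}, Trans. Amer. Math. Soc. {\bf 280} (1983), 239-246.

[LLO1] J. Lee, S. Lee, S. Oh, {\it The elliptic maximal function}, J. Funct. Anal. (2025).

[LLO2] J. Lee, S. Lee, S. Oh, {\it $L^p$ bound on the strong spherical maximal function}, Proc. Amer. Math. Soc. (2025).

[MR] G. Marletta, F. Ricci, {\it Two-parameter maximal functions associated with homogeneous surfaces in $\R^n$}, Studia Math. {\bf 130} (1998), 53-65.

[SS] P. Sj\"olin, F. Soria, {\it Estimates for multiparameter maximal operators of Schr\"odinger type}, J. Math. Anal. Appl. {\bf 411} (2014), 129-143.

[St1] E. M. Stein, {\it Maximal functions: spherical means}, Proc. Nat. Acad. Sci. U.S.A. {\bf 73} (1976), 2174-2175.

[St2] E. M. Stein, {\it Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

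[St3] E. M. Stein, {\it Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

[SW] E. M. Stein, S. Wainger, {\it Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. {\bf 8} (2001), 789-800.

[Z] J. Zahl, {\it On maximal functions associated to families of curves in the plane}, arXiv preprint, 2023.

\end{document}
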